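\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
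\newcommand{\ww}{\mathbf w}
\newcommand{\mC}{\operatorname{mC}}
\newcommand{\mS}{\operatorname{mS}}
\newcommand{\KTh}{\operatorname{K}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\act}{\operatorname{act}}
\newcommand{\id}{\mathrm{id}}

\title[Irreducibility of twisted Schubert sections]{Irreducibility of twisted Schubert sections and products of K-theoretic stable envelopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=G/P$ be a generalized flag variety. An intersection of translated Schubert cells carries a rank one local system for every choice of slopes adding up to zero. We prove that, for general enough slopes, integration over these intersections sends simple perverse sheaves on $X$ to simple perverse sheaves on the space of translations. Hence the twisted intersection cohomology of a general Schubert section of any irreducible subvariety is zero or an irreducible monodromy representation. For smooth subvarieties its Hodge numbers are computed by the twisted motivic Chern classes of Koncki and Weber. It follows that the non-equivariant structure constants of K-theoretic stable envelopes, in the Segre normalization, are polynomials without internal zeros. This holds in every type and for all slopes, and it includes the ordinary motivic Segre classes. We also obtain an explicit primitive element for the field of definition of a solution of any Schubert problem.
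\end{abstract}

\maketitle

\section{Introduction}

The motivic Chern classes \cite{BSY} of Schubert cells interpolate between the Schubert bases of K-theory and the Chern-Schwartz-MacPherson classes. They agree with the K-theoretic stable envelopes \cite{Ok} for one particular slope, see \cite{AMSS,FRW}. Koncki and Weber \cite{KW1} reached all the other slopes by twisting with a rounded-up fractional divisor. In \cite{KW2} they computed the twisted classes recursively, using Demazure-Lusztig operators with a parameter. For a non-integral parameter the quadratic relation takes the form $\mathcal T_{s,a}\circ\mathcal T_{s,-a}=-y\cdot\id$. In this paper we use the same relation on the level of sheaves to study products of the twisted classes.

Such products are governed by intersections of Schubert cells in general position. Brion \cite{Br} determined the signs of the structure constants in K-theory. Formulas for the structure constants of Chern and Segre classes are given in \cite{Su,KZJ}. Sch\"urmann, Simpson and Wang \cite{SSW} proved a generic vanishing theorem, which gives the sign of the Euler characteristic of a triple intersection. We ask how the cohomology of the intersection behaves when the cells move.

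Let $X=G/P$. Choose Schubert cells $X_{w_1}^\circ,\dots,X^\circ_{w_m}$ and let $c$ be the sum of their codimensions. Choose general enough fractional characters $\lambda_1,\dots,\lambda_m$ of $P$ with $\sum\lambda_i=0$. For $g=(g_1,\dots,g_m)\in G^m$ consider
$$Y_g=g_1X^\circ_{w_1}\cap\dots\cap g_mX^\circ_{w_m}\,.$$
The fractional line bundle $\LL(\lambda_i)$ is trivial on the $i$-th cell. The product of these trivializations is a multivalued function on $Y_g$, and it defines a rank one local system $\EE$. Our main result is the following.

\begin{thm*}[\ref{thm:main}, \ref{cor:monodromy}]
Let $\FF$ be a simple perverse sheaf on $X$. Up to a shift, the groups $H_c^*(Y_g,\FF\otimes\EE)$ are the stalks of a simple perverse sheaf on $G^m$, and this sheaf determines $\FF$. For general $g$ they are concentrated in degree $-c$, where they form a local system which is zero or irreducible.
\end{thm*}

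This is a counterpart, for all Schubert conditions in all flag varieties, of the irreducibility of the vanishing cohomology of hyperplane sections. The condition on the slopes is explicit. It is the same as the one required in the definition of stable envelopes.

The theorem has a numerical consequence. Let $\mC(w,\lambda)\in\KTh(X)[y]$ be the twisted motivic Chern class and let $\mS(w,\lambda)=\mC(w,\lambda)/\lambda_y(T^*X)$ be its Segre version. We call a polynomial \emph{gapless} if its coefficients are nonnegative and the exponents of its nonzero terms form an interval of integers, possibly empty.

\begin{thm*}[\ref{thm:constants}]
Let $\lambda$ and $\mu$ be arbitrary fractional characters of $P$. Write
$$\mS(u,\lambda)\cdot\mS(v,\mu)=\sum_w c_w(y)\,\mS(w,\lambda+\mu)\,.$$
Then $(-1)^d c_w(-q)$ is a gapless polynomial in $q$, where $d=l(u)+l(v)-l(w)-\dim X$.
\end{thm*}

The same holds for any number of factors, and after multiplication by the Segre class of any smooth irreducible subvariety. The coefficients are Hodge numbers of the local system above (Theorem \ref{thm:hodge}). Their sign needs only the concentration in one degree, in the spirit of \cite{SSW}. The point of the theorem is the absence of gaps, which comes from irreducibility. For $\lambda=\mu=0$ it is a statement about the ordinary motivic Segre classes of \cite{KZJ}, although the proof passes through fractional slopes.

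When the intersection is finite, we obtain a result in classical enumerative geometry. We state here the case of three conditions on a Grassmannian.

\begin{cor*}[\ref{cor:primitive}]
Consider three Schubert conditions in general position on a Grassmannian, with finitely many solutions. Let $p_i$ be the leading Pl\"ucker coordinate of the $i$-th cell, taken in a basis adapted to the $i$-th flag. Then $p_1p_2/p_3^2$ takes pairwise different values at the solutions.
\end{cor*}

The proof of the main theorem follows the left recursion of \cite{KW2}. Lengthening one of the elements $w_i$ by a simple reflection amounts to applying an integral transform along a line. This transform and its properties are known. It is the intertwining functor of Beilinson and Bernstein \cite{BB} at a non-integral wall, see also \cite{LY}, and it is a form of Katz's middle convolution \cite{Ka2}. Our contribution is to apply it to the family of all intersections $Y_g$, starting from the case in which every cell is a point. The closest earlier irreducibility results that we know concern the Radon transform on projective space \cite{Bry} and non-resonant Euler integrals on tori \cite{GKZ}. The passage from irreducibility to the absence of gaps is a standard use of Griffiths transversality.

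We do not prove unimodality of the structure constants, and we do not treat the torus-equivariant ones. We were also unable to settle Kumar's conjecture \cite{Ku} on the Schubert positivity of the Chern classes of Richardson cells, which was the original aim of this work.

\section{Notation}

All varieties are complex and quasi-projective. Sheaves have complex coefficients and all functors are derived.

\subsection{Flag varieties}

\begin{itemize}
\item $G$ is a semisimple, simply connected group. We fix a maximal torus, a Borel subgroup and a parabolic subgroup $\T\subset B\subset P$. The unipotent radical of $B$ is $U$.
\item $X=G/P$ and $n=\dim X$.
\item $\Phi^P$ is the set of positive roots which are not roots of the Levi factor of $P$.
\item $W$ is the Weyl group and $W^P$ is the set of minimal representatives of $W/W_P$. If $w\in W^P$, $\gamma>0$ and $w\gamma<0$, then $\gamma\in\Phi^P$.
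\item For $w\in W^P$ the Schubert cell $X_w^\circ=UwP/P$ has dimension $l(w)$. Its closure is $X_w$. We write $w^\vee\in W^P$ for the representative of $w_0wW_P$.
\item A \emph{slope} is an element $\lambda\in\Hom(P,\C^*)\otimes\Q$. It defines the fractional line bundle $\LL(\lambda)=G\times_P\C_{-\lambda}$.
\item A slope is \emph{general enough} if $\langle\lambda,\gamma^\vee\rangle\notin\Z$ for all $\gamma\in\Phi^P$. It is \emph{anti-ample} if all these numbers are negative.
\end{itemize}

Let $\alpha$ be a simple root and $s$ its reflection. Denote by $x(t)$, $x_-(t)$, $\dot s$ and $b(t)$ the images of
$$\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad
\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
\begin{pmatrix}t&-1\\0&t^{-1}\end{pmatrix}$$
under the corresponding homomorphism $\mathrm{SL}_2\to G$. The element $b(t)$ lies in $B$ and its image in $\T$ is $\alpha^\vee(t)$. Multiplying matrices we find
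\begin{equation}\label{eq:sl2}
x(t)\dot s=x_-(t^{-1})\,b(t)\,,\qquad x(t)\dot s\,x(r)\dot s=x(t-r^{-1})\dot s\,b(r)\,,
\end{equation}
for $t\ne0$ and $r\neq0$, respectively. For $w\in W$ let $\dot w$ be the product of the elements $\dot s$ along a reduced word.

For $w\in W^P$ and a character $\nu$ of $P$ define an invertible function on $U\dot wP$ by
$$f_{w,\nu}(u\dot wp)=\nu(p)\,.$$
It is well defined, because $\nu$ is trivial on unipotent elements. It is a trivializing section of $\LL(\nu)$ over $X_w^\circ$, and
\begin{equation}\label{eq:weight}
f_{w,\nu}(bh)=(w\nu)(b)\cdot f_{w,\nu}(h)\qquad\text{for }b\in B\,.
\end{equation}

\begin{lemma}\label{lem:cell}
Suppose that $sw\in W^P$ and $l(sw)>l(w)$. Then $w\in W^P$ and $w^{-1}\alpha\in\Phi^P$. The map
$$\A^1\times X_w^\circ\to X_{sw}^\circ\,,\qquad (t,z)\mapsto x(t)\dot s z$$
is an isomorphism, and $f_{sw,\nu}(x(t)\dot s h)=f_{w,\nu}(h)$ for $h\in U\dot wP$.
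\end{lemma}

\begin{proof}
The root $w^{-1}\alpha$ is positive and $sw$ sends it to $-\alpha$, so it lies in $\Phi^P$. The claims about $w$ and about the cells are standard. Write $h=u'x(r)\dot wp$ with $u'\in U\cap\dot s^{-1}U\dot s$. Then
$$x(t)\dot s h=\big(x(t)\dot su'\dot s^{-1}\big)\cdot\dot s\dot w\cdot\big(\dot w^{-1}x(r)\dot w\big)p\,.$$
Both bracketed elements lie in $U$, which proves the last claim.
\end{proof}

\subsection{Twisted motivic Chern classes}

Fix a reduced word for $w\in W^P$ and let $p_w\colon Z_w\to X$ be the Bott-Samelson resolution of $X_w$. The boundary $\partial Z_w=\sum_j\partial_jZ_w$ is a simple normal crossing (SNC) divisor, and its complement is isomorphic to $X_w^\circ$.

Let $\lambda$ be a slope and let $N>0$ be an integer such that $N\lambda$ is a character. We treat $f_{w,N\lambda}$ as a rational section of $p_w^*\LL(N\lambda)$ and put $\Delta_{w,\lambda}=\frac1N\operatorname{div}(f_{w,N\lambda})$. The Chevalley formula, recalled in \cite{KW2}, states that
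\begin{equation}\label{eq:chevalley}
\Delta_{w,\lambda}=\sum_{j=1}^{l(w)}\langle\lambda,\gamma_j^\vee\rangle\,\partial_jZ_w\,,
\end{equation}
where $\gamma_j\in\Phi^P$ are the positive roots made negative by $w$.

\begin{df}[\cite{KW1,KW2}]
The twisted motivic Chern class of $X_w^\circ$ is
$$\mC(w,\lambda)=p_{w*}\Big(\lambda_y\big(\Omega^1_{Z_w}(\log\partial Z_w)\big)\cdot\OO_{Z_w}\big(\lceil\Delta_{w,\lambda}\rceil-\partial Z_w\big)\Big)\in\KTh(X)[y]\,,$$
where $\lambda_y(E)=\sum_p y^p[\Lambda^pE]$. We put
$$\mS(w,\lambda)=\mC(w,\lambda)/\lambda_y(T^*X)\in\KTh(X)\otimes\Q(y)\,.$$
\end{df}

The class $\mC(w,0)$ is the motivic Chern class of the cell. For general enough $\lambda$ the equivariant version of $q^{-l(w)/2}\mC(w,\lambda)$, with $y=-q$, is the stable envelope of slope $\lambda$, see \cite[Theorem 7.1]{KW1}. We work with the non-equivariant classes.

\begin{rem}\label{rem:perturb}
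Let $\lambda$ be any slope and let $\lambda^-$ be anti-ample. For small rational $\varepsilon>0$ the slope $\lambda+\varepsilon\lambda^-$ is general enough. By \eqref{eq:chevalley} this perturbation does not change the round-up, so $\mC(w,\lambda+\varepsilon\lambda^-)=\mC(w,\lambda)$. If $\lambda$ is general enough, then $\lceil\Delta_{w,\lambda}\rceil-\partial Z_w=\lfloor\Delta_{w,\lambda}\rfloor$.
\end{rem}

\subsection{Perverse sheaves}

We use the following facts from \cite[Sections 4.1--4.3]{BBD}.

\begin{enumerate}
\item[(P1)] For an affine morphism $f$ the functor $f_*$ is right t-exact and $f_!$ is left t-exact.
\item[(P2)] Let $f$ be smooth and surjective, with connected fibers of dimension $e$. Then $f^*[e]$ is exact and fully faithful on perverse sheaves, and its essential image is closed under subquotients. In particular it preserves simple objects.
\item[(P3)] The push-forward along a closed embedding is exact and fully faithful, and it preserves simple objects. The restriction of a simple perverse sheaf to an open set is zero or simple. In the second case the sheaf is the intermediate extension of its restriction.
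\end{enumerate}

For $\theta\in\Hom(\T,\C^*)\otimes\Q$ let $\KK_\theta$ be the rank one local system on $B$ spanned by the branches of $(N\theta)^{1/N}$, where $N\theta$ is a character. Its pull-back along $\alpha^\vee\colon\C^*\to B$ is nontrivial exactly when $\langle\theta,\alpha^\vee\rangle\notin\Z$. For a nontrivial rank one local system $\KK$ on $\C^*$ and the inclusion $j\colon\C^*\to\A^1$ we have
\begin{equation}\label{eq:kummer}
H_c^*(\C^*,\KK)=0\,,\qquad j_!\KK\simeq j_*\KK\,.
\end{equation}

\section{Intertwining functors}

In this section we recall the sheaf-theoretic counterpart of the twisted Demazure-Lusztig operator. The material goes back to \cite{BB}. We need a version with an auxiliary parameter space, so we include the proofs.

Let $H$ be a variety and let $\act\colon G\times H\times B\to G\times H$ be given by $(g,h,b)\mapsto(gb,h)$. A constructible complex $A$ on $G\times H$ is called \emph{$\theta$-equivariant} if there exists an isomorphism $\act^*A\simeq A\boxtimes\KK_\theta$.

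\begin{lemma}\label{lem:sub}
A subquotient of a $\theta$-equivariant perverse sheaf is $\theta$-equivariant.
\end{lemma}

\begin{proof}
Let $A'$ be a subquotient of $A$ and let $\pr\colon G\times H\times B\to G\times H$ be the projection. After the shift by $\dim B$, the complex $\act^*A'\otimes\KK_{-\theta}$ is a subquotient of $\pr^*A$. By (P2) it is isomorphic to $\pr^*A''$ for a perverse sheaf $A''$. Restricting to $b=1$ we get $A''\simeq A'$.
\end{proof}

\begin{df}
Let $s$ be a simple reflection. Consider the maps
$$a,\pr\colon G\times H\times\A^1\to G\times H\,,\qquad a(g,h,t)=(g\,x(t)\dot s,h)\,,\quad \pr(g,h,t)=(g,h)\,.$$
The intertwining functor is defined by $I_s(A)=\pr_!a^*A[1]$.
\end{df}

\begin{pro}\label{pro:intertwiner}
Let $A$ be a $\theta$-equivariant perverse sheaf on $G\times H$. Suppose that $\langle\theta,\alpha^\vee\rangle\notin\Z$. Then
\begin{enumerate}
\item $I_s(A)$ is $s\theta$-equivariant,
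\item $I_s(A)$ is perverse,
\item $I_s(I_s(A))\simeq A$,
\item $I_s(A)$ is simple if $A$ is simple.
\end{enumerate}
\end{pro}

\begin{proof}
We omit the variable $h$, and we write $A(\psi)$ for the pull-back of $A$ along a map given by a formula $\psi$.

\smallskip
\noindent{\bf 1)} The map $(t,b)\mapsto x(t)\dot sb$ is an isomorphism $\A^1\times B\to B\dot sB$. Hence we can write
$$b\,x(t)\dot s=x(t')\dot s\,b'\,,$$
where $t'$ and $b'$ are regular functions of $(b,t)$. The map $(b,t)\mapsto(b,t')$ is an automorphism of $B\times\A^1$. The image of $b'$ in $\T$ is obtained by applying $s$ to the image of $b$. Therefore
$$A(gb\,x(t)\dot s)\simeq A(g\,x(t')\dot s)\otimes\KK_{s\theta}(b)\,.$$
We push forward along $\A^1$. Base change and the projection formula give $\act^*I_s(A)\simeq I_s(A)\boxtimes\KK_{s\theta}$.

\smallskip
\noindent{\bf 2)} The map $a$ is smooth of relative dimension one, so $a^*A[1]$ is perverse. The map $\pr$ is affine. By (P1) it is enough to show that $\pr_!a^*A\simeq\pr_*a^*A$. This follows once we know that the two extensions of $a^*A$ to $G\times H\times\PP^1$, by $!$ and by $*$, agree.

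Use the coordinate $\tau=t^{-1}$ near infinity. For $\tau\ne0$ the first formula in \eqref{eq:sl2} gives
$$A(g\,x(t)\dot s)\simeq A(g\,x_-(\tau))\otimes\KK(\tau)\,,$$
where $\KK$ is a nontrivial rank one local system on $\C^*$. The automorphism $(g,\tau)\mapsto(g\,x_-(\tau),\tau)$ extends over $\tau=0$, and it identifies this complex with $A\boxtimes\KK$. The two extensions of $A\boxtimes\KK$ agree by \eqref{eq:kummer} and the K\"unneth formula.

\smallskip
\noindent{\bf 3)} By base change, $I_s(I_s(A))$ is the compactly supported push-forward of
$$A(g\,x(t)\dot s\,x(r)\dot s)[2]$$
along the plane with coordinates $(t,r)$. On the open set $r\neq0$ put $z=t-r^{-1}$. By the second formula in \eqref{eq:sl2} the complex becomes $A(g\,x(z)\dot s)[2]\otimes\KK'(r)$ with $\KK'$ nontrivial. Its push-forward vanishes by \eqref{eq:kummer}.

On the line $r=0$ the element $x(t)\dot s^2$ lies in $B$ and has constant image in $\T$. So there the complex is $A(g)[2]$, and its push-forward along the line is $A$.

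\smallskip
\noindent{\bf 4)} Parts (1)--(3) apply also to $s\theta$. By (3), the functor $I_s$ sends nonzero $\theta$-equivariant or $s\theta$-equivariant perverse sheaves to nonzero ones. In particular $I_s(A)\ne0$. Suppose that there is an exact sequence
$$0\to A'\to I_s(A)\to A''\to0$$
with $A'$ and $A''$ nonzero. Both are $s\theta$-equivariant by Lemma \ref{lem:sub}. Applying $I_s$ we obtain a distinguished triangle of perverse sheaves, that is, an exact sequence
$$0\to I_s(A')\to A\to I_s(A'')\to0\,.$$
Its outer terms are nonzero, so $A$ is not simple.
\end{proof}

\section{Twisted Schubert sections}\label{s:sections}

We now apply the intertwining functors to the family of all intersections of translated cells.

\subsection{The transform}

Fix $\ww=(w_1,\dots,w_m)\in(W^P)^m$ and put $c=\sum_i(n-l(w_i))$. Fix general enough slopes $\lambda_1,\dots,\lambda_m$ such that
$$\lambda_1+\dots+\lambda_m=0\,.$$
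Choose $N>0$ such that all $N\lambda_i$ are characters. Consider the incidence variety
$$\YY_\ww=\{(g,z)\in G^m\times X\;:\;z\in g_iX^\circ_{w_i}\text{ for all }i\}$$
with the projections $\pi\colon\YY_\ww\to G^m$ and $\ev\colon\YY_\ww\to X$. The fiber of $\pi$ over $g$ is $Y_g$. The formula
\begin{equation}\label{eq:F}
F(g,hP)=\prod_{i=1}^m f_{w_i,N\lambda_i}(g_i^{-1}h)
\end{equation}
does not depend on the representative $h$, because the slopes add up to zero. It defines an invertible function on $\YY_\ww$. Let $\EE$ be the local system spanned by the branches of $F^{-1/N}$.

\begin{df}
For a perverse sheaf $\FF$ on $X$ let
$$\RR_\ww(\FF)=\pi_!(\ev^*\FF\otimes\EE)[m\dim G-c]\,.$$
\end{df}

\begin{thm}\label{thm:main}
The complex $\RR_\ww(\FF)$ is perverse. If $\FF$ is simple, then so is $\RR_\ww(\FF)$. If $\RR_\ww(\FF)\simeq\RR_\ww(\FF')$, then $\FF\simeq\FF'$.
\end{thm}

We first explain what the theorem says about a general section.

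\begin{cor}\label{cor:monodromy}
Let $\FF$ be a simple perverse sheaf on $X$. There is a dense open set $\UU\subset G^m$ such that
$$H^k_c(Y_g,\FF\otimes\EE)=0\qquad\text{for }g\in\UU\,,\ k\neq-c\,,$$
and the groups $H_c^{-c}(Y_g,\FF\otimes\EE)$ form a local system $\HH$ on $\UU$. Either $\HH=0$, or $\HH$ is irreducible and determines $\FF$ up to isomorphism. The same holds on every smaller dense open set.
\end{cor}

\begin{proof}
Take $\UU$ on which the cohomology sheaves of $\RR_\ww(\FF)$ are locally constant. Since the complex is perverse, its restriction is $\HH[m\dim G]$ for a local system $\HH$. The stalks are computed by base change. The remaining claims follow from Theorem \ref{thm:main} and (P3).
\end{proof}

\subsection{Left induction}

The next lemma lifts the left recursion of \cite{KW2} to sheaves. Fix an index $i$. We treat $G^m$ as $G\times H$, where $G$ is the $i$-th factor and $H$ is the product of the others.

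\begin{lemma}\label{lem:recursion}
The complex $\RR_\ww(\FF)$ is $w_i\lambda_i$-equivariant. Suppose that $sw_i\in W^P$ and $l(sw_i)>l(w_i)$. Let $\ww'$ be obtained from $\ww$ by replacing $w_i$ with $sw_i$. Then
$$\RR_{\ww'}(\FF)\simeq I_s(\RR_\ww(\FF))\,.$$
\end{lemma}

\begin{proof}
The substitution $g_i\mapsto g_ib$ defines an action of $B$ on $\YY_\ww$. The map $\ev$ is invariant and the map $\pi$ is equivariant. By \eqref{eq:weight} the action multiplies $F$ by $(Nw_i\lambda_i)(b)^{-1}$. Hence it pulls $\EE$ back to $\EE\boxtimes\KK_{w_i\lambda_i}$, and the first claim follows by base change.

The fiber product of $a\colon G^m\times\A^1\to G^m$ and $\pi\colon\YY_\ww\to G^m$ consists of the triples $(g,t,z)$ such that
$$z\in g_i\,x(t)\dot sX^\circ_{w_i}\,,\qquad z\in g_jX^\circ_{w_j}\quad\text{for }j\ne i\,.$$
By Lemma \ref{lem:cell}, forgetting $t$ is an isomorphism onto $\YY_{\ww'}$, and it matches the two functions $F$. It also commutes with the maps to $X$. The second claim follows by base change. The shifts agree, because $c$ drops by one.
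\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use induction on $\sum l(w_i)$. Suppose that all $w_i$ are equal to $\id$. Then $\pi$ is a closed embedding with image $\{g:g_1P=\dots=g_mP\}$. The map $\ev$ is smooth and surjective. Its fibers are isomorphic to $P^m$, so they are connected of dimension $m\dim G-c$. Tensoring with $\EE$ is an autoequivalence of the category of perverse sheaves. All three claims follow from (P2) and (P3).

Any other tuple is of the form $\ww'$, as in Lemma \ref{lem:recursion}. By Lemma \ref{lem:cell} we have $w_i^{-1}\alpha\in\Phi^P$. Since $\lambda_i$ is general enough,
$$\langle w_i\lambda_i,\alpha^\vee\rangle=\langle\lambda_i,(w_i^{-1}\alpha)^\vee\rangle\notin\Z\,.$$
Thus Proposition \ref{pro:intertwiner} applies to the perverse sheaf $\RR_\ww(\FF)$. It shows that $\RR_{\ww'}(\FF)$ is perverse, and that it is simple when $\FF$ is. It also gives $I_s(\RR_{\ww'}(\FF))\simeq\RR_\ww(\FF)$, which proves the last claim.
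\end{proof}

\begin{rem}
At the first steps of the induction the general intersection $Y_g$ is empty, and $\RR_\ww(\FF)$ is supported on a proper subvariety of $G^m$. For this reason we work with all translations, although the applications concern only the general ones.
\end{rem}

\section{Hodge numbers}

In this section we compute the Hodge numbers of $\HH$ in terms of twisted motivic Chern classes. We keep the assumptions of Section \ref{s:sections}.

\subsection{The statement}

Let $V$ be a smooth irreducible projective variety and let $\varphi\colon V\to X$ be a morphism. We assume that
\begin{equation}\label{eq:simple}
\FF=\varphi_*\C_V[\dim V]\quad\text{is a simple perverse sheaf.}
\end{equation}
This holds for closed embeddings, in particular for $V=X$, and for small resolutions of irreducible subvarieties. Put
$$\mC(V)=\varphi_*\lambda_y(T^*V)\,,\qquad \mS(V)=\mC(V)/\lambda_y(T^*X)\,,\qquad d=\dim V-c\,.$$
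The local system of Corollary \ref{cor:monodromy} has stalks $\HH_g=H_c^d(\varphi^{-1}(Y_g),\EE)$.

\begin{thm}\label{thm:hodge}
After shrinking $\UU$, the bundle $\HH\otimes\OO_\UU$ carries a Hodge filtration by subbundles. Let $h^0,\dots,h^d$ be the ranks of its graded pieces. Then
$$\chi\Big(X,\;\mC(V)\cdot\prod_{i=1}^m\mS(w_i,\lambda_i)\Big)=(-1)^d\sum_{p=0}^d h^p\,(-y)^p\,,$$
and the polynomial $\sum_ph^pq^p$ is gapless.
\end{thm}

If the general intersection is empty, both sides are zero. The proof occupies the next two subsections.

\subsection{A normal crossing model}

Let $M=V\times Z_{w_1}\times\dots\times Z_{w_m}$. Let $D_M$ be the sum of the pull-backs of the divisors $\partial Z_{w_i}$, and let $\Delta_M$ be the sum of the pull-backs of the divisors $\Delta_{w_i,\lambda_i}$. For $g\in G^m$ consider
$$\psi_g=\varphi\times g_1p_{w_1}\times\dots\times g_mp_{w_m}\colon M\to X^{m+1}\,.$$
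Let $Z_g$ be the preimage of the small diagonal $\delta\colon X\to X^{m+1}$. These varieties are the fibers of a projective family $\ZZ\subset G^m\times M$.

Since $G$ acts transitively on $X$, the projection $\ZZ\to M$ is smooth. So $\ZZ$ is smooth and $D_M$ pulls back to an SNC divisor on it. By generic smoothness we may shrink $\UU$ so that $\ZZ$ and all the strata of this divisor are smooth over $\UU$. Then, for $g\in\UU$, the map $\psi_g$ and its restrictions to the strata of $D_M$ are transverse to $\delta$. Hence $Z_g$ is smooth of pure dimension $d$, or empty. The divisor $D=D_M|_{Z_g}$ is SNC and its complement is $\varphi^{-1}(Y_g)$. Put $\Delta=\Delta_M|_{Z_g}$.

\begin{lemma}\label{lem:euler}
For $g\in\UU$ we have
$$\chi\Big(X,\;\mC(V)\cdot\prod_{i=1}^m\mS(w_i,\lambda_i)\Big)=\sum_p y^p\,\chi\big(Z_g,\;\Omega^p_{Z_g}(\log D)\otimes\OO(\lfloor\Delta\rfloor)\big)\,.$$
\end{lemma}

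\begin{proof}
Let $\xi=\lambda_y(\Omega^1_M(\log D_M))\cdot\OO(\lfloor\Delta_M\rfloor)$. By Remark \ref{rem:perturb} and the K\"unneth formula
$$\mC(V)\cdot\prod_i\mC(w_i,\lambda_i)=\delta^*\psi_{g*}\xi\,.$$
Let $e\colon Z_g\to X$ be the induced map. By transversality $\delta^*\psi_{g*}\xi=e_*(\xi|_{Z_g})$, rounding down commutes with restriction to $Z_g$, and there is an exact sequence of vector bundles
$$0\to e^*(T^*X)^{\oplus m}\to\Omega^1_M(\log D_M)|_{Z_g}\to\Omega^1_{Z_g}(\log D)\to0\,.$$
The projection formula gives
$$e_*(\xi|_{Z_g})=\lambda_y(T^*X)^m\cdot e_*\big(\lambda_y(\Omega^1_{Z_g}(\log D))\cdot\OO(\lfloor\Delta\rfloor)\big)\,.$$
We divide by $\lambda_y(T^*X)^m$ and take the Euler characteristic.
\end{proof}

\subsection{The Hodge filtration}

We need the following classical result.

\begin{thm}[{\cite[II.6]{De} and \cite[Theorem 3.2]{EV}}]\label{thm:EV}
Let $Z$ be a smooth projective variety and $D$ an SNC divisor. Let $F$ be an invertible function on $Z\setminus D$ and put $\Delta=\frac1N\operatorname{div}(F)$. The operator $\nabla=d+\frac1N\frac{dF}{F}$ is a logarithmic connection on $\OO(\lfloor\Delta\rfloor)$. Its residues are the fractional parts of the coefficients of $\Delta$. The spectral sequence of its logarithmic de Rham complex
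$$E_1^{p,k}=H^k\big(Z,\Omega^p_Z(\log D)\otimes\OO(\lfloor\Delta\rfloor)\big)\;\Longrightarrow\; H^{p+k}\big(Z\setminus D,\;\C\cdot F^{-1/N}\big)$$
degenerates at $E_1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
By \eqref{eq:F} the divisor of $F$ on $Z_g$ is $N\Delta$, so Theorem \ref{thm:EV} applies. By \eqref{eq:chevalley} every component of $D$ has a non-integral coefficient in $\Delta$. Thus $\EE$ has nontrivial monodromy around every component. It follows from \eqref{eq:kummer} that its $!$-extension and $*$-extension to $Z_g$ agree. Therefore
$$H^*(\varphi^{-1}(Y_g),\EE)=H^*_c(\varphi^{-1}(Y_g),\EE)\,.$$
By Corollary \ref{cor:monodromy} this cohomology is concentrated in degree $d$. The degeneration implies that $E_1^{p,k}=0$ unless $p+k=d$. Setting $h^p=\dim E_1^{p,d-p}$ we get
$$\chi\big(Z_g,\Omega^p_{Z_g}(\log D)\otimes\OO(\lfloor\Delta\rfloor)\big)=(-1)^{d-p}h^p\,.$$
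Together with Lemma \ref{lem:euler} this proves the formula. It also shows that $h^p$ does not depend on $g\in\UU$.

The function $F$, and hence the connection $\nabla$, is defined on the whole family over $\UU$. The relative logarithmic de Rham cohomology in degree $d$ is $\HH\otimes\OO_\UU$, and $\HH$ is the sheaf of flat sections of the Gauss-Manin connection $\nabla^{GM}$. Since the numbers $h^p$ are constant, the Hodge filtration $\mathrm{Fil}^\bullet$ consists of subbundles. It satisfies Griffiths transversality
$$\nabla^{GM}(\mathrm{Fil}^{p+1})\subset\mathrm{Fil}^p\otimes\Omega^1_\UU\,,$$
see \cite[Section 1.4]{Ka1}.

Suppose that $h^p=0$, while $h^{p'}\ne0$ and $h^{p''}\neq0$ for some $p'<p<p''$. Then $\mathrm{Fil}^{p+1}=\mathrm{Fil}^p$, so this subbundle is preserved by $\nabla^{GM}$. It is neither zero nor the whole bundle. Its flat sections form a proper nonzero local subsystem of $\HH$, which contradicts Corollary \ref{cor:monodromy}.
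\end{proof}

\begin{ex}
Let $V=X=\PP^1$ and let all the cells be open. The slopes are non-integral numbers $a_1,\dots,a_m$ with sum zero. Let $k$ be the sum of their fractional parts. Then $\lfloor\Delta\rfloor$ has degree $-k$, and
$$h^0=k-1\,,\qquad h^1=m-k-1\,.$$
Here $\HH$ is the Lauricella local system of \cite{DM}. The assumption on the slopes cannot be dropped. If all $a_i$ vanish, then $H^2_c(Y_g,\EE)\neq0$.
\end{ex}

\section{Structure constants}

We translate Theorem \ref{thm:hodge} into a statement about multiplication in $\KTh(X)\otimes\Q(y)$. We still assume \eqref{eq:simple}. Note that $\mS(X)=1$.

\subsection{Products of twisted classes}

\begin{thm}\label{thm:constants}
Let $r\ge1$ and $u_1,\dots,u_r\in W^P$. Let $\lambda_1,\dots,\lambda_r$ be arbitrary slopes and let $\lambda$ be their sum. There is a unique expansion
$$\mS(V)\cdot\prod_{i=1}^r\mS(u_i,\lambda_i)=\sum_{w\in W^P}c_w(y)\,\mS(w,\lambda)\,.$$
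Put $d=\dim V-l(w)-\sum_i(n-l(u_i))$. Then $(-1)^dc_w(-q)$ is a gapless polynomial with integer coefficients, of degree at most $d$.
\end{thm}

For the proof we need the orthogonality of stable envelopes \cite{Ok}. In our conventions it can be read off from Theorem \ref{thm:hodge}.

\begin{lemma}\label{lem:dual}
Let $\lambda$ be general enough and $u,v\in W^P$. Then
$$\chi\big(X,\;\mS(u,\lambda)\cdot\mC(v^\vee,-\lambda)\big)=\delta_{u,v}\,.$$
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:hodge} with $V=X$ and $m=2$. For general $g$ the variety $Y_g$ is isomorphic to $X_u^\circ\cap w_0X^\circ_{v^\vee}$. If $u=v$, this is a point and the answer is $1$. Otherwise it has a $\T$-action without fixed points, so $\chi(Y_g)=0$. The Euler characteristic of a rank one local system equals that of the variety. Hence $\sum_p h^p=(-1)^d\chi(Y_g)=0$, and all $h^p$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constants}]
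Replace each $\lambda_i$ by $\lambda_i+\varepsilon\lambda^-$, and thus $\lambda$ by $\lambda+r\varepsilon\lambda^-$. By Remark \ref{rem:perturb} this changes none of the classes in the statement. So we may assume that $\lambda_1,\dots,\lambda_r$ and $\lambda$ are general enough.

The group $\KTh(X)$ has rank $|W^P|$. By Lemma \ref{lem:dual} the classes $\mS(w,\lambda)$ form a basis of $\KTh(X)\otimes\Q(y)$, and
$$c_w(y)=\chi\Big(X,\;\mC(V)\cdot\mS(w^\vee,-\lambda)\cdot\prod_{i=1}^r\mS(u_i,\lambda_i)\Big)\,.$$
The $r+1$ slopes in this formula add up to zero, and $X_{w^\vee}^\circ$ has codimension $l(w)$. We conclude by Theorem \ref{thm:hodge}.
\end{proof}

\subsection{The untwisted case}

For the zero slope the two extreme coefficients are classical. Let $\OO_w$ be the class of the structure sheaf of $X_w$, and let $\mathcal I_w$ be the class of the ideal sheaf of its boundary. Write
$$\mathcal I_u\cdot\mathcal I_v=\sum_w a^w_{u,v}\,\mathcal I_w\,,\qquad \OO_u\cdot\OO_v=\sum_w b^w_{u,v}\,\OO_w\,.$$

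\begin{cor}
Let $d=l(u)+l(v)-l(w)-n\ge1$. Suppose that $a^w_{u,v}$ and $b^w_{u,v}$ are both nonzero. Then each of the monomials $1,y,\dots,y^d$ occurs in the coefficient of $\mS(w,0)$ in $\mS(u,0)\cdot\mS(v,0)$. For general $g_1,g_2,g_3$ we have
$$\big|\chi(g_1X_u^\circ\cap g_2X_v^\circ\cap g_3X^\circ_{w^\vee})\big|\;\ge\;|a^w_{u,v}|+|b^w_{u,v}|+d-1\,.$$
\end{cor}

\begin{proof}
Take $V=X$ and the slopes $(\varepsilon\lambda^-,\varepsilon\lambda^-,-2\varepsilon\lambda^-)$. Write $D=D_1+D_2+D_3$ according to the three factors. Then $\lfloor\Delta\rfloor=-D_1-D_2$. Using Serre duality in the second formula, we obtain
$$(-1)^dh^0=\chi(Z_g,\OO(-D_1-D_2))\,,\qquad (-1)^dh^d=\chi(Z_g,\OO(-D_3))\,.$$
It is known that $p_{w*}[\OO_{Z_w}]=\OO_w$, that $p_{w*}[\OO_{Z_w}(-\partial Z_w)]=\mathcal I_w$ and that $\chi(X,\OO_u\cdot\mathcal I_{v^\vee})=\delta_{u,v}$, see \cite{Br}. By transversality the two Euler characteristics above are equal to $a^w_{u,v}$ and $b^w_{u,v}$. Hence $h^0$ and $h^d$ are nonzero, and Theorem \ref{thm:hodge} gives $h^p\geq1$ for $0<p<d$. Finally $\sum_ph^p=|\chi(Y_g)|$.
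\end{proof}

\section{Finite intersections}

When the section is finite, the Hodge filtration is trivial. Irreducibility still has a concrete meaning.

\begin{cor}\label{cor:primitive}
Let $V\subset X$ be an irreducible closed subvariety of dimension $c$, possibly singular. Suppose that $V\cap Y_g$ is nonempty for general $g$. Let $\nu_1,\dots,\nu_m$ be characters of $P$ with sum zero, such that $\langle\nu_i,\gamma^\vee\rangle\ne0$ for all $i$ and all $\gamma\in\Phi^P$. Then
$$F(g,hP)=\prod_{i=1}^mf_{w_i,\nu_i}(g_i^{-1}h)$$
generates the function field of $\ev^{-1}(V)$ over $\C(G^m)$. Equivalently, for general $g$ it takes pairwise different values at the points of $V\cap Y_g$.
\end{cor}

\begin{proof}
The map $\ev$ is smooth with irreducible fibers of dimension $m\dim G-c$. So $\ev^{-1}(V)$ is irreducible and generically finite over $G^m$. Choose $N$ greater than all the numbers $|\langle\nu_i,\gamma^\vee\rangle|$. Then the slopes $\lambda_i=\nu_i/N$ are general enough.

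Let $\FF$ be the intersection complex of $V$. After shrinking $\UU$, the part $\YY$ of $\ev^{-1}(V)$ lying over $\UU$ is a finite \'etale cover of $\UU$, and it maps to the smooth locus of $V$. Hence $\HH=\pi_*(\EE|_\YY)$.

Shrinking $\UU$ again, we factor $\pi$ into finite \'etale maps $\YY\xrightarrow{\rho}\YY'\xrightarrow{\pi'}\UU$, where the function field of $\YY'$ is $\C(G^m)(F)$. The function $F$ descends to $\YY'$, so $\EE|_\YY=\rho^*\EE'$ for a rank one local system $\EE'$. The inclusion $\EE'\subset\rho_*\rho^*\EE'$ gives a nonzero local subsystem $\pi'_*\EE'\subset\HH$ of rank $\deg\pi'$. By Corollary \ref{cor:monodromy} it is the whole of $\HH$. Therefore $\deg\rho=1$.
\end{proof}

\begin{ex}
Let $V=X$ be a Grassmannian and let $\omega$ be the character of the Pl\"ucker line bundle. Then $f_{w,\omega}$ is, up to sign, the leading Pl\"ucker coordinate of the cell $X_w^\circ$. The choice $(\nu_1,\nu_2,\nu_3)=(\omega,\omega,-2\omega)$ gives the function $p_1p_2/p_3^2$ from the introduction.
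\end{ex}

\end{document}
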